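\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
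\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\diag}{\mathrm{diag}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Poisson cohomology and group orbits]
{Poisson cohomology of homogeneous spaces and intersections of group orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute Poisson cohomology in terms of the Lu--Yakimov partitions, for
Poisson homogeneous spaces that come from a Manin triple with reductive
double and solvable dual. Every weight space is finite dimensional. Those
satisfying a dominance condition, among them the torus invariants, are direct
sums of twisted de Rham cohomology groups of strata. For the standard Poisson
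structure on a flag variety, a conjugacy class, a symmetric space or a simple
group, the invariant Poisson cohomology is the singular cohomology of the open
stratum. For very general multiparameter structures we find the entire Poisson
cohomology of all conjugacy classes and of all flag varieties other than the
adjoint and coadjoint ones. For Grassmannians the answer involves rational
Catalan numbers.
\end{abstract}
\maketitle

\section{Introduction}

The cohomology $H^\bullet_\pi(X)$ of a Poisson manifold $(X,\pi)$ contains its
Casimir functions, outer derivations, infinitesimal deformations and
obstructions. It is hard to compute when the rank of $\pi$ varies, even for the
basic examples of Lie theory. We study it for the following class of spaces.
Let $D$ be a connected complex affine algebraic group whose Lie algebra $\fd$
has a nondegenerate invariant symmetric form, and let $\fd=\fu+\fu'$ be a
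splitting into Lagrangian subalgebras. Assume that $\fu$ is the Lie algebra of
a closed connected subgroup $U$. If $L\subset D$ is a closed subgroup with
Lagrangian Lie algebra, then $Z=D/L$ is a Poisson variety, and each $U$-orbit
\[
X\subset Z
\]
is a Poisson homogeneous space of $U$. Lu and Yakimov \cite{LY} showed that the
orbits of the normalizer of $\fu'$ cut $X$ into regular Poisson submanifolds,
which we call strata. Our aim is to recover $H^\bullet_\pi(X)$ from the
topology of these strata.

The first main result, Theorem \ref{first}, holds for every splitting. It
identifies $H^\bullet_\pi(X)$ with the cohomology of the Lie algebra $\fu'$
with coefficients in the local cohomology of $\cO_Z$ along $X$. These
coefficients form a module over all of $\fd$, so the center of the enveloping
algebra of $\fd$ acts on Poisson cohomology.

The second main result, Theorem \ref{second}, uses this action when $\fd$ is
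reductive and $\fu'$ contains the nilradical of a Borel subalgebra. The
normalizer of $\fu'$ is then a Borel subgroup $B$, and a torus
$T\subset U\cap B$ acts on $H^\bullet_\pi(X)$. We prove that all weight spaces
are finite dimensional. For every weight $\lambda$ that satisfies a dominance
and regularity condition, and in particular for $\lambda=0$, we prove that
\begin{equation}\label{main}
H^k_\pi(X)_\lambda\;\cong\;\bigoplus_O H_{\rm dR}^{k-\codim O}(X\cap O,\,\cL_O).
\end{equation}
The sum is over the $B$-orbits $O\subset Z$ that solve an explicit linear
equation, and $\cL_O$ is a flat line bundle.

In \S\ref{gg} we take $\fd=\fg\oplus\fg$, where $\fg$ is the Lie algebra of a
simple group $G$, with the standard splitting or any of its multiparameter
versions. For every flag variety we obtain
\[
H^\bullet_\pi(G/P)^T\cong H^\bullet(X^\circ,\C),
\]
where $X^\circ\subset G/P$ is the open projected Richardson variety. For very
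general parameters, and apart from the adjoint and coadjoint varieties, the
rest of the cohomology consists of one class of top degree for each $T$-fixed
point. This identifies the invariant Poisson cohomology of the full flag
variety with the dual of an Ext group of Verma modules. It also gives the
Poisson--Betti numbers of ${\rm Gr}(k,n)$, $\gcd(k,n)=1$, in terms of rational
Dyck paths. There are parallel results for conjugacy classes, symmetric spaces
and $G$ itself.

Lu \cite{Lu1,Lu2} described the cotangent Lie algebroid of a Poisson
homogeneous space, and expressed its Poisson cohomology as a relative Lie
algebra cohomology with coefficients in the functions on the group. Theorem
\ref{first} starts from her description. Feng and Tsygan \cite{FT} studied the
homology of Poisson Lie groups and quantum groups, and Evens and Lu \cite{EL}
treated the real Bruhat--Poisson structure on a flag manifold. Hong \cite{Ho}
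computed the holomorphic Poisson cohomology of toric structures on projective
spaces. We know of no earlier computation for complex flag varieties in
general. The idea that only certain distinguished strata contribute is due to
Pym and Schedler \cite{PS}. It was carried out for log symplectic manifolds
with normal crossings boundary in \cite{MPS}. Our spaces need not be log
symplectic, and their boundaries need not have normal crossings. In place of a
local normal form we use the Casselman--Osborne lemma \cite{CO}, in the manner
familiar from the study of $\fn$-homology of induced representations \cite{HS}.

Two cases are left open. For weights that fail the dominance and regularity
condition we prove only finite dimensionality and a vanishing criterion; for
the standard structure such weights do occur. For the Belavin--Drinfeld
splittings with nonsolvable $\fu'$ we prove only Theorem \ref{first}.

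All varieties are complex, and sheaves are taken in the Zariski topology. By
definition, $H^\bullet_\pi(X)$ is the hypercohomology of
$(\wedge^\bullet T_X,[\pi,\cdot\,])$. It is the polynomial Poisson cohomology
if $X$ is affine, and the holomorphic one if $X$ is projective. We write
$\Hyp_Y$ for hypercohomology with supports in a locally closed set $Y$.

\section{The Poisson spaces $D/L$}

\subsection{The cotangent Lie algebroid}
Let $D$, $U$, $\fu'$, $L$, $Z$ and $X$ be as in the Introduction. Denote by
$\fl_z$ the stabilizer of $z\in Z$ in $\fd$; it is Lagrangian. The Lie algebra
$\fd$ acts on $\cO_Z$ by $(yf)(z)=\frac{d}{dt}\big|_{0}f(e^{-ty}z)$. Choose
dual bases $\{x_i\}$ of $\fu$ and $\{\xi_i\}$ of $\fu'$, and put
\[
\{f,g\}=\sum_i (x_if)(\xi_ig).
\]
This is a nonzero multiple of the Poisson structure $\Pi_{\fu,\fu'}$ of
\cite[Theorem 2.3]{LY}, and $X$ is a Poisson submanifold. Rescaling does not
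change Poisson cohomology.

\begin{remark}\label{scope}
The spaces $X$ are the Poisson homogeneous spaces of the form $U/(U\cap L)$ in
Drinfeld's classification \cite{Dr}. If $\fd$ is reductive, they include all
$U$-orbits in the variety of Lagrangian subalgebras of $\fd$. Indeed, let $Q$
be the stabilizer in $D$ of a point of that variety. Then
$\fq^\perp=[\fq,\fq]$ by \cite[Proposition 3.3]{LY}, so $\fq^\perp$ is the Lie
algebra of a closed connected normal subgroup $Q^\perp$ of $Q$. The group
$L=Q^\perp(U\cap Q)$ has Lagrangian Lie algebra by
\cite[Proposition 2.5]{LY}. The Poisson map $D/L\to D/Q$ identifies the
$U$-orbits of the base points.
\end{remark}

For a Lie algebroid $\cA$ and a representation $E$, let $C(\cA,E)$ be the
Chevalley--Eilenberg complex of sheaves. We use the same notation for a Lie
algebra and a sheaf of modules over it. If $Y$ is a smooth subvariety
transversal to the anchor, then the elements of $\cA|_Y$ with anchor tangent to
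$Y$ form a Lie algebroid $\cA_Y$ on $Y$.

Let $\fu'\ltimes Z$ be the action Lie algebroid. Since $\fu+\fu'=\fd$, its
anchor is transversal to $X$. The next lemma is essentially contained in
\cite{Lu1,Lu2}.

\begin{lemma}\label{cotangent}
The cotangent Lie algebroid of $X$ is isomorphic to $(\fu'\ltimes Z)_X$.
\end{lemma}

\begin{proof}
For a local function $f$ on $Z$ set
\[
\sigma_f=\sum_i(x_if)\xi_i,\qquad \tau_f=\sum_i(\xi_if)x_i,\qquad
\nabla f=\sigma_f+\tau_f .
\]
Then $\la\nabla f,y\ra=yf$ for $y\in\fd$, so $\nabla f(z)\in\fl_z^\perp=\fl_z$.
Hence $\sigma_f$ and $-\tau_f$ define the same vector field $\{f,\cdot\}$,
which is tangent to $X$. The $x_i$ span the tangent spaces of $X$. Therefore
$df\mapsto\sigma_f$ is a well defined injective bundle map
$T^*X\to(\fu'\ltimes Z)_X$ that respects the anchors. It is bijective because
$\dim\fu'=\dim Z$.

Write $[\,,]_0$ for the pointwise bracket. For $x\in\fu$,
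\begin{align*}
x\{f,g\}&=\tau_g(xf)+\sigma_f(xg)+\la[x,\tau_g]_0,\nabla f\ra
+\la[x,\sigma_f]_0,\nabla g\ra\\
&=\sigma_f(xg)-\sigma_g(xf)+\la x,[\sigma_f,\sigma_g]_0\ra
+\la x,[\tau_g,\tau_f]_0\ra .
\end{align*}
The last term vanishes since $\fu$ is isotropic. As $\la x,\sigma_f\ra=xf$, this
says that $\sigma_{\{f,g\}}$ is the algebroid bracket of $\sigma_f$ and
$\sigma_g$.
\end{proof}

\subsection{First main theorem}
We need the Thom isomorphism for algebraic Lie algebroids.

\begin{lemma}\label{thom}
Let $\cA$ be a Lie algebroid on a smooth variety $Z$, and let $E$ be a
representation of $\cA$ on a vector bundle. If $Y\subset Z$ is smooth, locally
closed, of codimension $m$ and transversal to the anchor, then canonically
\[
\Hyp^k(Y,C(\cA_Y,E))\cong\Hyp^{k+2m}_Y(Z,C(\cA,E)).
\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is closed. The local cohomology of $\cO_Z$ along $Y$ is
a single sheaf $\cH$ in degree $m$, so the right side is
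$\Hyp^{k+m}(Z,C(\cA,E\otimes\cH))$. Let $f_1,\dots,f_m$ be local equations of
$Y$, and let $d$ be the algebroid differential. By transversality the $df_i$
are part of a local basis of $\cA^*$. The section
\[
\omega=df_1\wedge\dots\wedge df_m\otimes(f_1\cdots f_m)^{-1}
\]
of $\wedge^m\cA^*\otimes\cH$ is closed. It does not depend on the $f_i$, being
the image of the fundamental class of $Y$. Its annihilator in
$\wedge^\bullet\cA^*$ is the ideal $\mathcal J$ generated by the $f_i$ and the
$df_i$. Multiplication by $\omega$ therefore identifies $C(\cA_Y,E)[-m]$ with a
subcomplex $F_0$ of $C(\cA,E\otimes\cH)$. It remains to show that the quotient
is locally exact.

Let $F_j$ be generated over $\wedge^\bullet\cA^*\otimes E$ by the monomials
\[
\bigwedge_{i\in A}df_i\otimes\prod_{i=1}^m f_i^{-n_i-1},
\qquad n_i\ge0,\quad \sum_i n_i+m-|A|\le j .
\]
These subcomplexes exhaust $C(\cA,E\otimes\cH)$. Choose local sections $s_i$ of
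$\cA$ with $s_i(f_k)=\delta_{ik}$, and put $\varepsilon=\sum f_is_i$. The
contraction $\iota_\varepsilon$ preserves each $F_j$. The Lie derivative
$[d,\iota_\varepsilon]$ maps $\wedge^\bullet\cA^*\otimes E$ into
$\mathcal J\otimes E$, and multiplies the monomial above by
$|A|-m-\sum n_i$. It thus acts on $F_j/F_{j-1}$ as $-j$. Hence $F_j/F_{j-1}$ is
exact for $j>0$.
\end{proof}

The complex $C(T^*X,\cO_X)$ is the Poisson complex of $X$. Lemmas
\ref{cotangent} and \ref{thom} now give the following.

\begin{theorem}\label{first}
For every Lagrangian splitting and every $U$-orbit $X\subset Z$ of codimension
$m$,
\[
H^k_\pi(X)\cong\Hyp_X^{k+2m}\big(Z,\,C(\fu',\cO_Z)\big).
\]
The isomorphism is equivariant for the normalizer of $\fu'$ in $U$.
\end{theorem}

\section{The case of a reductive Lie algebra}\label{red}

Assume from now on that $D$ is reductive and that $\fu'$ contains the
nilradical $\fn$ of the Lie algebra $\fb$ of a Borel subgroup $B$. Then
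$\fu'\subset\fn^\perp=\fb$, and $B$ is the normalizer of $\fu'$. The Lie
algebra $\ft=\fu\cap\fb$ is complementary to $\fu'$ in $\fb$. It meets $\fn$
trivially, so the identity component $T$ of $U\cap B$ is a torus. Fix a maximal
torus $H$ with $T\subset H\subset B$. We have $\dim\ft=\frac12\dim\fh$.

Let $W_D$ be the Weyl group, $\rho_D$ the half sum of the roots of $\fn$, and
$Q_+$ the monoid that these roots generate. Given a weight $\lambda$ of $T$,
let $\nu$ be the character of $\fb$ that equals $\lambda$ on $\ft$ and vanishes
on $\fu'$. Set
\[
\eta=\nu+\rho_D\in\fh^* .
\]
Call $\eta$ \emph{dominant} if $\la\eta,\alpha^\vee\ra$ is not a negative
integer for any positive root $\alpha$, and \emph{regular} if none of these
numbers is zero. A regular $\eta$ has trivial stabilizer in $W_D$. For dominant
$\eta$ one has \cite[\S3.5]{Hu}
\begin{equation}\label{dom}
\beta\in Q_+,\quad \eta+\beta\in W_D\,\eta\qquad\Longrightarrow\qquad\beta=0 .
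\end{equation}

\subsection{Borel orbits in $D/L$}\label{orbits}
We use a theorem of Delorme \cite{De}, see also \cite[Theorem 3.4]{LY}: every
Lagrangian subalgebra of $\fd$ has the form
\begin{equation}\label{delorme}
\{x+\theta x\mid x\in\fm_1\}+V+\fr .
\end{equation}
Here $\fp=\fm+\fr$ is a parabolic subalgebra with nilradical $\fr$, its Levi
factor is $\fm=\fm_1\oplus\fm_2\oplus\fz$ with center $\fz$, the map
$\theta\colon\fm_1\to\fm_2$ is a Lie algebra isomorphism, and $V\subset\fz$ has
half the dimension of $\fz$.

Assigning to $z$ the parabolic subalgebra of $\fl_z$ gives an equivariant map
$Z\to\cF$ onto a flag variety of $D$. Let $C\subset\cF$ be a $B$-orbit and $c$
its $H$-fixed point. Let $Z_C$ and $Z_c$ be their preimages in $Z$. Write the
stabilizer of $c$ as $\fp_c=\fm+\fr_c$ with $\fm\supset\fh$. The Levi subgroup
$M$ acts transitively on $Z_c$, and $\fr_c$ acts trivially. For $z\in Z_c$ the
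algebra $\fl_z$ has the form \eqref{delorme}, in which only $\theta=\theta_z$
depends on $z$.

Put $B_M=B\cap M$. Let $\rho_M$ and $\rho_c$ be the half sums of the roots of
$\fn\cap\fm$ and $\fr_c$. Let $W_M$ and $W_1$ be the Weyl groups of $\fm$ and
$\fm_1$. A subscript $i=1,2$ on $\fh$, $\fn$ or a linear form denotes
intersection with, or restriction to, $\fm_i$.

Call $z\in Z_c$ \emph{special} if $\theta_z(\fh_1)=\fh_2$. Then
\[
\ft_z:=\fh\cap\fl_z=\{h+\theta_zh\mid h\in\fh_1\}\oplus V,
\qquad \dim\ft_z=\dim\ft,
\]
and $\fb\cap\fl_z=\ft_z+\fn\cap\fl_z$. The $B$-orbits $O\subset Z_C$ correspond
to the $B_M$-orbits $O'=O\cap Z_c$. By the Bruhat decomposition of $\fm_1$,
special points exist, and if $z$ is one of them, these orbits are represented
by the special points $\dot wz$, $w\in W_1$. In particular $B$ has finitely
many orbits in $Z$. All of them are transversal to $X$, and the intersections
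$X\cap O$ are regular Poisson submanifolds by \cite[Proposition 2.13]{LY}.

We record the weights of the normal bundles $N_C$ of $C\subset\cF$ and $N'$ of
$O'\subset Z_c$. The weights of $N_C$ at $c$ are the negatives of the roots of
$\fn\cap\fr_c$. Their sum is
\[
\delta_C=-(\rho_D+\rho_c-\rho_M).
\]
At a special point $z$, the space $V$ acts trivially on $N'$. The weights of
$\ft_z/V\cong\fh_1$ on $N'$ are the negatives of the roots of
$\fn_1\cap\theta_z^{-1}\fn_2$. Their sum is $-\rho_M|_{\ft_z}$.

\begin{definition}
A $B$-orbit $O\subset Z$ with normal bundle $N_O$ is \emph{$\lambda$-resonant}
if the stabilizer $\fb\cap\fl_z$ of a point $z\in O$ acts on the fiber of
$\det N_O$ by the character $\nu$. The action of $\fb$ then defines a flat
connection on the line bundle $\cL_O=\det N_O\otimes\C_{-\nu}$ over $O$.
\end{definition}

Adding the two sums of weights, we see that the orbit of a special point
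$z\in Z_c$ is $\lambda$-resonant if and only if
\begin{equation}\label{res}
(\eta+\rho_c)|_{\ft_z}=0 .
\end{equation}
The open orbit is $0$-resonant, and its connection is trivial.

\subsection{Central characters}
We identify the center $Z(\fm)$ of the enveloping algebra $U(\fm)$ with the
$W_M$-invariant polynomials on $\fh^*$ by the Harish-Chandra isomorphism, and
similarly for $\fd$. The Casselman--Osborne lemma \cite{CO} states that, for
any $\fm$-module $E$, an element $u\in Z(\fm)$ acts on
$H^\bullet(\fn\cap\fm,E)$ as the element $\mu\mapsto u(\mu+\rho_M)$ of
$\Sym\fh$.

\begin{lemma}\label{CO}
Let $\cG$ be a bounded complex of sheaves of $\fm$-modules on a variety, $Y$ a
locally closed subset, and $\mu\in\fh^*$. For all $u\in Z(\fm)$, the operator
$u-u(\mu+\rho_M)$ is nilpotent on $\Hyp_Y(C(\fb_M,\cG\otimes\C_{-\mu}))$. The
same holds with $\fd,\fb,\rho_D$ in place of $\fm,\fb_M,\rho_M$.
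\end{lemma}

\begin{proof}
For a single module this follows from the Casselman--Osborne lemma and the
Hochschild--Serre spectral sequence of $\fn\cap\fm\subset\fb_M$. Apply this to
the stalks, and use the spectral sequences for hypercohomology.
\end{proof}

For each $c'\in\cF$, the center of $U(\fp_{c'}/\fr_{c'})$ acts on the fiber
$Z_{c'}$ by differential operators. Conjugation by $D$ identifies all these
centers canonically with one algebra $\cZ$. So $\cZ$ acts on $\cO_Z$ by
differential operators that commute with $D$ and with $\cO_{\cF}$. At an
$H$-fixed point $c$ we have $\cZ=Z(\fm)$.

\begin{lemma}\label{center}
1) An element $u\in Z(\fd)$ acts on $\cO_Z$ as the element
$\chi\mapsto u(\chi-\rho_c)$ of $\cZ=Z(\fm)$.

2) Let $z\in Z_c$ be special. If $u\in Z(\fm)$ vanishes at all
$\chi\in\fh^*$ with $\chi|_{\ft_z}=0$, then $u$ acts on $\cO_Z$ as zero.
\end{lemma}

\begin{proof}
By $D$-equivariance it suffices to evaluate at one point $z\in Z_c$. Elements
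of $\fl_zU(\fd)$ send every function to a function that vanishes at $z$.

For 1), write $u=u'+u''$ with $u'\in Z(\fm)$ and $u''\in\fr_cU(\fd)$. Then
$u'(\chi)=u(\chi-\rho_c)$, and $u''$ does not contribute.

For 2), let $v\mapsto v^t$ be the antiautomorphism of an enveloping algebra
that is $-1$ on the Lie algebra. On the center it corresponds to
$\chi\mapsto-\chi$. The ideal in question is therefore generated by $V$ and the
elements $v-\theta_z(v^t)$, $v\in Z(\fm_1)$. All of these lie in
$\fl_zU(\fd)$.
\end{proof}

\subsection{Second main theorem}

\begin{theorem}\label{second}
Let $X$ be a $U$-orbit in $Z$ and $\lambda$ a weight of $T$.

1) The space $H^\bullet_\pi(X)_\lambda$ is finite dimensional. It vanishes if
$Z$ has no $\lambda$-resonant orbit.

2) If $\eta$ is dominant and regular, then each $Z_C$ contains at most one
$\lambda$-resonant orbit, and for all $k$
\[
H^k_\pi(X)_\lambda\cong\bigoplus_{O\ \lambda\text{\rm -resonant}}
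H^{k-\codim O}_{\rm dR}(X\cap O,\,\cL_O).
\]
This applies in particular to $\lambda=0$.
\end{theorem}

\begin{proof}
Let $m=\codim X$ and $\cC=C(\fb,\cO_Z\otimes\C_{-\nu})$. The algebra $\cZ$ acts
on $\cC$. We compute $\Hyp_X(\cC)$ by separating first the cells $C$, and then
the orbits over one cell.

\smallskip
\noindent\emph{Step 1: passage from $\fu'$ to $\fb$.}
Choose a $T$-stable open set in which $X$ is closed. By Sumihiro's theorem
\cite{Su}, this set and the complement of $X$ in it have finite covers by
$T$-stable affine open sets. The relative \v Cech complex $K$ of $\cO_Z$ is a
complex of $\fd$-modules on which $\ft$ acts semisimply. It satisfies
$\Hyp_X(C(\fa,\cO_Z\otimes\C_{-\nu}))=H(\fa,K\otimes\C_{-\nu})$ for
$\fa=\fu'$ and $\fa=\fb$.

Now $\ft$ acts trivially on $\fb$-cohomology, and $\fb=\ft\ltimes\fu'$. The
$\ft$-invariant subcomplex of $C(\fb,K\otimes\C_{-\nu})$ is
$C(\fu',K)_\lambda\otimes\wedge^\bullet\ft^*$. Theorem \ref{first} gives
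\begin{equation}\label{step1}
\Hyp_X^{\bullet+2m}(\cC)\cong H^\bullet_\pi(X)_\lambda\otimes\wedge^\bullet\ft^* .
\end{equation}

Suppose that this space is nonzero, and fix a special point $z\in Z_c$.
Consider the closed set
$\Sigma=W_D\{\chi-\rho_c\mid\chi|_{\ft_z}=0\}\subset\fh^*$. By Lemma
\ref{center}, every $u\in Z(\fd)$ that vanishes on $\Sigma$ acts as zero. By
Lemma \ref{CO}, such a $u$ has $u(\eta)=0$. Hence $\eta\in\Sigma$, and
\eqref{res} holds at a special point $\dot wz$ with $w\in W_D$. This proves the
vanishing statement in 1).

\smallskip
\noindent\emph{Step 2: one cell.}
Fix $C$, of codimension $e$, and put $Y=X\cap Z_C$. The local cohomology of
$\cO_Z$ along $Z_C$ is a sheaf of $\fd$-modules in degree $e$. It has an
exhaustive filtration by pole order, which is preserved by $\fb$ and $\cZ$. The
graded pieces are the pullbacks to $Z_C$ of the bundles
$E=\Sym^jN_C\otimes\det N_C$, $j\geq0$.

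A subgroup of the unipotent radical of $B$ acts simply transitively on $C$. It
identifies $Z_C$ with $C\times Z_c$. It also identifies the action groupoid of
$B$ on $Z_C$ with the product of the pair groupoid of $C$ and the action
groupoid of the stabilizer $B_c$ on $Z_c$. The character $\nu$ vanishes on the
Lie algebra of this subgroup. Therefore
\[
C(\fb,E\otimes\cO_{Z_C}\otimes\C_{-\nu})\cong
\Omega^\bullet_C\boxtimes
C\big(\fb_M,\,C(\fn\cap\fr_c,E_c)\otimes\cO_{Z_c}\otimes\C_{-\nu}\big),
\]
where we used that $\fb_c=\fb_M\ltimes(\fn\cap\fr_c)$ and that $\fr_c$ acts
trivially on $Z_c$. The algebra $\cZ$ acts through the factor $\cO_{Z_c}$.

Filter the finite complex $C(\fn\cap\fr_c,E_c)$ by $B_M$-stable subcomplexes
with one dimensional quotients. The weights of these quotients have the form
$\delta_C-\beta$ with $\beta\in Q_+$. Taking all $j$ together, each $\beta$
occurs finitely often, and $\beta=0$ occurs exactly once, in cochain degree
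zero. Thus $\Hyp^{\bullet+e}_Y(\cC)$ is computed by a filtered complex whose
graded pieces are shifts of
\[
\cC_\beta=\Omega^\bullet_C\boxtimes
C(\fb_M,\cO_{Z_c}\otimes\C_{-\nu_\beta}),\qquad\nu_\beta=\nu-\delta_C+\beta .
\]
Note that $\nu_\beta+\rho_M=\eta+\rho_c+\beta$. By Lemma \ref{CO}, the algebra
$\cZ=Z(\fm)$ has the single generalized eigenvalue $\eta+\rho_c+\beta$ on
$\Hyp_Y(\cC_\beta)$. By Lemma \ref{center}, $Z(\fd)$ has there the single
generalized eigenvalue $\eta+\beta$.

On the other hand, Lemma \ref{CO} for $\fd$ shows that $\eta$ is the only
generalized eigenvalue of $Z(\fd)$ on $\Hyp_Y(\cC)$. Hypercohomology with
supports commutes with direct limits, and taking a generalized eigenspace is
exact on locally finite modules. So only the finitely many pieces with
$\eta+\beta\in W_D\,\eta$ contribute to $\Hyp_Y(\cC)$. If $\eta$ is dominant,
\eqref{dom} gives an isomorphism of $\cZ$-modules
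\begin{equation}\label{step2}
\Hyp^{\bullet+e}_Y(\cC)\cong\Hyp^\bullet_Y(\cC_0).
\end{equation}

\smallskip
\noindent\emph{Step 3: one orbit.}
Let $O=C\times O'$ be a $B$-orbit in $Z_C$, with special point $z\in O'$. Let
$e'$ be the codimension of $O'$ in $Z_c$, and put $\fa=\fb_M\cap\fl_z$.
Filtering by pole order again, we see that
$\Hyp^{\bullet+e'}_{X\cap O}(\cC_\beta)$ is computed by a complex on $O$ with
graded pieces
\begin{equation}\label{piece}
\Omega^\bullet_C\boxtimes C(\fb_M,E'\otimes\C_{-\nu_\beta}),
\qquad E'=\Sym^jN'\otimes\det N' .
\end{equation}
The algebra $\fb_M$ acts transitively on $O'$. Filter \eqref{piece} by powers
of the ideal generated by $\Omega^1_O$. The graded pieces are tensor products
of $\Omega^p_O$ with an $\cO_O$-linear complex of equivariant vector bundles,
whose fiber at $z$ is
\begin{equation}\label{fiber}
C(\fa,E'_z\otimes\C_{-\nu_\beta}).
\end{equation}
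The cohomology of \eqref{fiber} is that of its $\ft_z$-invariant part.

By \S\ref{orbits}, the weights of $\ft_z$ on $\wedge^\bullet\fa^*\otimes E'_z$
have the form $-\rho_M-\beta'$, where $\beta'$ is a sum of positive roots of
$\fm_1$. Taking all $j$ together, each $\beta'$ occurs finitely often, and
$\beta'=0$ occurs only on $\wedge^\bullet\ft_z^*\otimes\det N'_z$. The
invariant part of \eqref{fiber} consists of the terms with
\begin{equation}\label{weight}
(\eta+\rho_c+\beta+\beta')|_{\ft_z}=0 .
\end{equation}
Hence \eqref{piece} is exact for all but finitely many $j$. Each remaining
piece is built, up to quasi-isomorphism, from finitely many de Rham complexes
of flat vector bundles on $O$. Lemma \ref{thom}, applied to $X\cap O\subset O$
and the tangent algebroid, shows that it has finite dimensional cohomology with
supports in $X\cap O$. Together with Step 2 and \eqref{step1}, this completes
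the proof of 1).

Now let $\eta$ be dominant and regular, and $\beta=0$. Suppose first that no
$W_M$-conjugate of $\eta+\rho_c$ vanishes on $\ft_z$. Then $Z_C$ has no resonant
orbit. Moreover, some element of $Z(\fm)$ acts as zero on $\cO_{Z_c}$ by Lemma
\ref{center} and invertibly on $\Hyp_Y(\cC_0)$ by Lemma \ref{CO}. So
$\Hyp_Y(\cC_0)=0$.

Otherwise $-\theta_z^*\eta_2\in W_1\eta_1$ for every special $z\in Z_c$.
Equation \eqref{weight} implies $\eta_1+\beta'=-\theta_z^*\eta_2$. Since
$\eta_1$ is dominant for $\fm_1$, \eqref{dom} forces $\beta'=0$. By
\eqref{res}, only resonant orbits contribute, and for these only the piece
$j=0$. Resonance of the orbit of $\dot wz$, $w\in W_1$, requires
$w^{-1}\eta_1=-\theta_z^*\eta_2$. Since $\eta_1$ is regular, $Z_C$ contains at
most one resonant orbit.

Let $O$ be resonant. Choose a space $\Theta$ of characters of $\fb_M$ that
restricts isomorphically onto $\ft_z^*$. Its elements are closed cochains, so
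the anchor defines a map of complexes
\[
\Omega^\bullet_O(\cL_O)\otimes\wedge^\bullet\Theta\longrightarrow
\Omega^\bullet_C\boxtimes C(\fb_M,\det N'\otimes\C_{-\nu_0}).
\]
On the fibers \eqref{fiber} it is the inclusion of $\wedge^\bullet\ft_z^*$ in
$C(\fa,\C)$, which induces an isomorphism onto the invariant part. So the map
is a quasi-isomorphism. The subvariety $X\cap O$ has codimension $m$ in $O$,
and $\codim O=e+e'$. By \eqref{step2} and Lemma \ref{thom},
\begin{equation}\label{step3}
\Hyp^{\bullet+2m}_{X\cap Z_C}(\cC)\cong
H_{\rm dR}^{\bullet-\codim O}(X\cap O,\cL_O)\otimes\wedge^\bullet\ft_z^* .
\end{equation}
If $Z_C$ has no resonant orbit, the left side is zero.

\smallskip
\noindent\emph{Step 4: different cells do not interact.}
Fix an $H$-fixed point $c_0\in\cF$ with Levi factor $\fm_0$, and identify $\cZ$
with $Z(\fm_0)$. If $c=wc_0$, then by \eqref{step2} the only generalized
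eigenvalue of $\cZ$ on $\Hyp_{X\cap Z_C}(\cC)$ is the $W_{M_0}$-orbit of
$w^{-1}\eta+\rho_{c_0}$. The form $\rho_{c_0}$ is $W_{M_0}$-invariant and
$\eta$ is regular, so this orbit determines $wW_{M_0}$, and hence $C$.

Filter $\cF$ by closed unions of cells, adding one cell at a time. The
connecting maps in the resulting long exact sequences commute with $\cZ$, so
they vanish. Thus
\[
\Hyp_X(\cC)\cong\bigoplus_C\Hyp_{X\cap Z_C}(\cC).
\]
Compare \eqref{step1} with \eqref{step3}. All spaces are finite dimensional and
$\dim\ft_z=\dim\ft$. Dividing the Poincar\'e polynomials by
$(1+t)^{\dim\ft}$ gives 2).
\end{proof}

Let $X^\circ$ be the intersection of $X$ with the open $B$-orbit. By
transversality it is dense in $X$.

\begin{corollary}\label{reductive}
If $L$ is reductive, then $H^\bullet_\pi(X)^T\cong H^\bullet(X^\circ,\C)$.
\end{corollary}

\begin{proof}
Here $\cF$ is a point, so the open orbit is the only $0$-resonant orbit. The
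algebraic de Rham cohomology of $X^\circ$ is its singular cohomology by
Grothendieck's comparison theorem.
\end{proof}

\section{Poisson cohomology for the splittings of $\fg\oplus\fg$}\label{gg}

\subsection{The standard splitting and its multiparameter versions}
Let $G$ be a connected simple group with opposite Borel subgroups $B_\pm$,
maximal torus $T=B_+\cap B_-$ and Weyl group $W$. Let $w_0\in W$ be the longest
element and $\rho$ the half sum of the positive roots. Identify $\ft$ with
$\ft^*$ by the Killing form $(\,,)$. Put $D=G\times G$, with the difference of
the Killing forms of the two factors. For $S\in\mathfrak{so}(\ft)$ let
\[
U=G_{\diag},\qquad
\fu'=(\fn_+\oplus\fn_-)+\{((S+1)h,(S-1)h)\mid h\in\ft\}.
\]
For $S=0$ this is the standard splitting. The others are the remaining
splittings with empty Belavin--Drinfeld triple. In the notation of \S\ref{red},
$B=B_+\times B_-$, $\rho_D=(\rho,-\rho)$, and the torus is $T\cong T_{\diag}$.

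The character $\nu=(\nu_1,\nu_2)$ attached to a weight $\lambda$ satisfies
$\nu_1+\nu_2=\lambda$ and $\nu_1-\nu_2=S\lambda$. Hence $\eta=(a,-b)$, where
\[
a=\rho+\tfrac12(1+S)\lambda,\qquad b=\rho-\tfrac12(1-S)\lambda .
\]
The form $\eta$ is dominant and regular exactly when $a$ and $b$ are so for
$B_+$.

\subsection{Resonant orbits}
For a set $J$ of simple roots, let $P_J\supset B_+$ be the corresponding
parabolic subgroup and $N_J$ its unipotent radical. Let $\sigma_J$ be the sum
of the roots of $N_J$, and $w_{0,J}$ the longest element of $W_J$. Set
\[
L_J=\{(p_1,p_2)\in P_J\times P_J\mid p_1^{-1}p_2\in N_J\},\qquad Z_J=D/L_J .
\]
The $U$-orbit of the base point is $G/P_J$. For $S=0$ it carries the standard
Poisson structure, up to a scalar. If $J$ consists of all simple roots, then
$Z_J\cong G$, the $U$-orbits are the conjugacy classes, and the open $B$-orbit
is $B_+B_-$.

The $B$-orbits $O_{w,v}=B(\dot w,\dot v)L_J$ are indexed by pairs
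$(w,v)\in W\times W$, modulo simultaneous right multiplication by $W_J$. The
point $z=(\dot w,\dot v)L_J$ is special, with
$\ft_z=\{(wh,vh)\mid h\in\ft\}$ and $\rho_c=\frac12(w\sigma_J,v\sigma_J)$. By
\eqref{res}, the orbit $O_{w,v}$ is $\lambda$-resonant if and only if
\begin{equation}\label{resgg}
v^{-1}b-w^{-1}a=\sigma_J .
\end{equation}
For $X=G/B_+$ the stratum $X\cap O_{w,v}$ is the open Richardson variety
\[
R_{v,w}=(B_+wB_+\cap B_-vB_+)/B_+ .
\]
So Theorem \ref{second} reads as follows.

\begin{proposition}
For any $S$, the space $H^\bullet_\pi(G/B_+)_\lambda$ vanishes unless
$v^{-1}b-w^{-1}a=2\rho$ for some $v,w\in W$. If $a$ and $b$ are dominant and
regular, then
\[
H^k_\pi(G/B_+)_\lambda\cong
\bigoplus_{\substack{v\le w\\ v^{-1}b-w^{-1}a=2\rho}}
H_{\rm dR}^{k-\codim R_{v,w}}(R_{v,w},\cL_{O_{w,v}}).
\]
\end{proposition}

\subsection{Flag varieties and conjugacy classes}
We say that $S$ is \emph{very general} if it lies outside a suitable countable
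union of proper affine subspaces of $\mathfrak{so}(\ft)$. For $P_J\ne G$, the
weight $\sigma_J$ is proportional to a root only when $G/P_J$ is an adjoint or
coadjoint variety, that is, when $P_J$ is the parabolic subgroup attached to
the highest root or the highest short root.

\begin{theorem}\label{flags}
1) For every $S$, every $J$ and every $G$-orbit $X\subset Z_J$,
\[
H^\bullet_\pi(X)^T\cong H^\bullet(X^\circ,\C).
\]
If $X=G/P_J$, then $X^\circ$ is the image in $G/P_J$ of $R_{1,w^J}$, where
$w^J=w_0w_{0,J}$. If $X$ is a conjugacy class, then $X^\circ=X\cap B_+B_-$.

2) If $S$ is very general and $X$ is a conjugacy class, then
$H^\bullet_\pi(X)\cong H^\bullet(X\cap B_+B_-,\C)$.

3) Let $X=G/P_J$ have dimension $N>0$, and assume that $\sigma_J$ is not
proportional to a root. If $S$ is very general, then as $T$-modules
\[
H^k_\pi(X)\cong H^k(X^\circ,\C)\quad(k\neq N),\qquad
H^N_\pi(X)\cong H^N(X^\circ,\C)\oplus\bigoplus_{w\in W/W_J}\C_{-w\sigma_J},
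\]
where $T$ acts trivially on $H^\bullet(X^\circ,\C)$.
\end{theorem}

\begin{proof}
1) For $\lambda=0$, equation \eqref{resgg} is
$v^{-1}\rho+w^{-1}w_0\rho=\sigma_J$. For $x\in W$ we have
\[
(x\rho,\sigma_J)\le(\rho,\sigma_J)=\tfrac12(\sigma_J,\sigma_J),
\]
with equality only for $x\in W_J$. Pairing the equation with $\sigma_J$ shows
that $v\in W_J$, so we may take $v=1$. Then $w^{-1}\rho=\rho-\sigma_J$, which
gives $w=w^J$. Thus $O_{w^J,1}$ is the only $0$-resonant orbit. It must be the
open orbit, and Theorem \ref{second} gives the isomorphism.

A point of $G/P_J$ lies in $O_{w^J,1}$ exactly when it has the form $gP_J$ with
$g\in B_-\cap B_+\dot w^JN_J$. Since $w^J$ sends the positive roots of $W_J$ to
positive roots, $B_+\dot w^JN_J=B_+\dot w^JB_+$. This identifies $X^\circ$.

2) and 3). Let $\lambda\neq0$. For fixed $\lambda,v,w$, equation \eqref{resgg}
is affine in $S$. There are countably many such triples, so for very general
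$S$ we need only consider those for which it holds identically. As $S$ varies,
$S\lambda$ fills the hyperplane $\lambda^\perp$. Hence $wv^{-1}$ fixes
$\lambda^\perp$ pointwise. It is therefore the identity, or the reflection
$s_\beta$ in a root $\beta$ proportional to $\lambda$.

In the second case the left side of \eqref{resgg} is
\[
v^{-1}(b-s_\beta a)=v^{-1}(\rho-s_\beta\rho)=\la\rho,\beta^\vee\ra\,v^{-1}\beta .
\]
This is a nonzero multiple of a root, which is excluded in both 2) and 3). In
the first case $v=w$, and \eqref{resgg} says that $\lambda=-w\sigma_J$. In 2)
we have $\sigma_J=0$, so no orbit is $\lambda$-resonant, and 2) follows from 1)
and Theorem \ref{second}.

In 3) the only possible nonzero weights are $\lambda=-w\sigma_J$. Such a
$\lambda$ is not proportional to any root $\alpha$, so
$\la S\lambda,\alpha^\vee\ra$ is a nonconstant function of $S$. For very
general $S$, no $\la a,\alpha^\vee\ra$ or $\la b,\alpha^\vee\ra$ is an integer.
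Hence $a$ and $b$ are dominant and regular. The only $\lambda$-resonant orbit
is $O_{w,w}$. It meets $X$ in the single point
$(B_+wP_J\cap B_-wP_J)/P_J=\{wP_J\}$, so it has codimension $N$. By Theorem
\ref{second}, $H^\bullet_\pi(X)_\lambda$ is one dimensional and sits in degree
$N$.
\end{proof}

\begin{example}
Let $N=\ell(w_0)$, and let $M(\mu)$ be the Verma module of highest weight
$\mu$. Extensions in category $\cO$ are given by
\[
{\rm Ext}^i(M(-2\rho),M(0))\cong H_c^{i+N}(R_{1,w_0},\C),
\]
see \cite{RSW}. By Poincar\'e duality, for the standard structure and for every
other $S$,
\[
H^k_\pi(G/B_+)^T\cong{\rm Ext}^{N-k}\big(M(-2\rho),M(0)\big)^* .
\]
\end{example}

\begin{example}
For $X={\rm Gr}(k,n)$, the variety $X^\circ$ is the open positroid variety, on
which the $n$ cyclically consecutive Pl\"ucker coordinates are nonzero
\cite{KLS}. Its Betti numbers for $\gcd(k,n)=1$ were found by Galashin and Lam
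\cite{GL}. Their formula and Theorem \ref{flags} give, for every $S$,
\[
\sum_i\dim H^i_\pi(X)^T\,t^i=
(1+t)^{n-1}\sum_\gamma t^{(k-1)(n-k-1)-2\,{\rm area}(\gamma)} .
\]
The sum is over the $\frac1n\binom nk$ Dyck paths $\gamma$ in a
$k\times(n-k)$ rectangle, and ${\rm area}(\gamma)$ counts the full squares
between $\gamma$ and the diagonal. For $n\ge3$ and very general $S$, adding
$\binom nk t^{k(n-k)}$ gives the Poincar\'e polynomial of all of
$H^\bullet_\pi(X)$. For $\mathbb P^2$ the result is $1+2t+4t^2$; compare
\cite{Ho}. For ${\rm Gr}(2,5)$ it is $(1+t)^4(1+t^2)+10t^6$.
\end{example}

\subsection{Symmetric spaces and the group $G$}
Let $\vartheta$ be an automorphism of $G$, and let $L\subset G\times G$ be its
graph. The $U$-orbits in $D/L\cong G$ are the twisted conjugacy classes. One of
them is $G/G^\vartheta$, which is a symmetric space if $\vartheta$ is an
involution. By Corollary \ref{reductive}, the invariant Poisson cohomology of
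each of them is the singular cohomology of its open stratum.

Finally, give $G\cong U$ the Poisson Lie structure defined by the splitting.
Let $G^{w_0,w_0}=B_+w_0B_+\cap B_-w_0B_-$ be the open double Bruhat cell.

\begin{corollary}
For every $S$, one has
$H^\bullet_\pi(G)^{T\times T}\cong H^\bullet(G^{w_0,w_0},\C)$.
\end{corollary}

\begin{proof}
Equip $\fd\oplus\fd$ with the difference of the two forms and the splitting
$(\fu\oplus\fu)+(\fu'\oplus\fu')$, and take $L=D_{\diag}$. Then
$(D\times D)/L\cong D$. Its Poisson structure is, up to a scalar, the
difference of the right and left translates of $\sum\xi_i\wedge x_i$. The
$(U\times U)$-orbit of the identity is $U$ with its Poisson Lie structure, by
\cite[Proposition 2.2]{LY}. The open $(B\times B)$-orbit is
$B_+w_0B_+\times B_-w_0B_-$, and it meets $U$ in $G^{w_0,w_0}$. Apply
Corollary \ref{reductive}.
\end{proof}

\end{document}
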